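\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=15pt

\title[Coincidences of two projective structures]{Coincidences of the theta and Hodge projective structures}
\author{Claude}
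\date{Autonomous unpublished manuscript}


\begin{abstract}
Second order theta functions and Hodge theory each produce a projective
structure on a compact Riemann surface. The two are known to differ for a
general surface. We prove that in every genus they coincide for only finitely
many surfaces. In genus at least two these surfaces, counted with indices, give
the orbifold Euler characteristic of the moduli space. In genus one every
coincidence is forced by automorphisms, and in every higher genus some
coincidence is not.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a compact connected Riemann surface of genus $g\geq 1$, and let
$\Delta$ be the diagonal of $S:=X\times X$. Two sections of $K_S(2\Delta)$ with
biresidue $1$ can be attached to $X$ without making any choice. The first,
$\eta_X$, comes from the Hodge decomposition of $H^1(X,\C)$, and it governs the
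second fundamental form of the Torelli map \cite{CFG}. The second, $\sigma_X$,
was introduced by Biswas, Ghigi and Vai \cite{BGV}. It is the pullback, by the
difference map $S\lra J^0(X)$, of a section of $2\Theta$ orthogonal to those
vanishing at the origin. By a construction of Biswas and Raina \cite{BR}, these
bidifferentials induce projective structures $\beta^\eta_X$ and
$\beta^\theta_X$ on $X$; the former is studied in \cite{BCFP}. Writing $M_1$ for
$M_{1,1}$, set
\[
Z_g\,:=\,\{[X]\in M_g\,\mid\, \beta^\theta_X=\beta^\eta_X\}.
\]
This set contains every $[X]$ with $\sigma_X=\eta_X$.

The main theorem of \cite{BGV} says that $\sigma_X\neq\eta_X$ for a general
elliptic curve, so that $Z_1\neq M_1$. It is also observed there that $Z_1$
contains the square and the hexagonal curve, and the problem of understanding
this locus is raised. Biswas and Vai \cite{BV} then computed
$\overline\partial\beta^\theta$ and deduced that $Z_g\neq M_g$ for every $g$.
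Thus $Z_g$ is a proper real analytic subset of $M_g$. As far as we know, no
better bound for its dimension was available.

Our main result is that \emph{$Z_g$ is finite for every $g\geq1$} (Theorem
\ref{thm:finite}). In particular $\sigma_X=\eta_X$ for only finitely many $X$ of
genus $g$. Both loci are nonempty in every genus, so the bound on their
dimension is optimal.

It is then natural to ask which points they are. Call $X$ \emph{rigid} if it has
no nonzero holomorphic quadratic differential invariant under $\Aut(X)$; for
$g=1$, automorphisms are required to fix the origin. A rigid surface lies in
$Z_g$, because $\beta^\theta_X-\beta^\eta_X$ is an invariant quadratic
differential. One might hope that there are no other points. We settle this in
every genus, and we count the points of $Z_g$.
\begin{enumerate}
\item For $g\geq 2$ each point of $Z_g$ has an integer index, and
\[
\sum_{[X]\in Z_g}\frac{\ind(X)}{\#\Aut(X)}\,=\,\frac{B_{2g}}{4g(g-1)},
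\]
where $B_{2g}$ is the Bernoulli number (Theorem \ref{thm:mass}).
\item For $g\geq2$, every finite group of mapping classes is realized by
symmetries of a surface in $Z_g$ (Theorem \ref{thm:real}). Consequently
$\#Z_g\geq 2^{\sqrt g/5}$ for large $g$ (Corollary \ref{cor:many}).
\item $Z_1$ consists of the square and the hexagonal curve (Proposition
\ref{prop:g1}), while for every $g\geq2$ the set $Z_g$ contains a surface that
is not rigid (Theorem \ref{thm:nonrigid}).
\end{enumerate}

In Section \ref{sec:f} we identify $Z_g$ with the critical locus of a function
$f$ on $M_g$, the logarithm of the Gaussian sum over the period lattice. For
$g=1$ this sum is the one studied by Montgomery \cite{Mo}, and Proposition
\ref{prop:g1} can also be deduced from his work.

Finiteness is proved in Section \ref{sec:finite}. By o-minimality, an infinite
critical locus would contain an arc. We regard the arc as a curve in the product
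of the moduli space with its complex conjugate. The positivity of the Siegel
metric shows that the periods along this curve satisfy more algebraic relations
than are allowed by the Ax--Schanuel theorem of \cite{BCFN,BT}. For an earlier
use of functional transcendence to rule out the degeneracy of a real analytic
map defined by periods, see \cite{ACZ}.

The function $f$ is not proper on $M_g$, since it stays bounded near curves of
compact type. In Section \ref{sec:boundary} we show that Morse theory applies to
it all the same. Section \ref{sec:count} contains the count. Formulas of this
kind for other functions appear in \cite{Ash} and \cite{KKK}. The final Section
\ref{sec:rigid} compares $Z_g$ with the set of rigid surfaces.

Some questions remain. We obtain no explicit upper bound for $\#Z_g$, and no
complete list of $Z_g$ for any $g\geq2$. We also do not know whether the
critical points of $f$ are nondegenerate. If they are, then (1) gives
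$\#Z_g\geq g^{(2+o(1))g}$.

\section{A function on the Siegel space}\label{sec:f}

Let $\HH_g$ be the Siegel space. For $\tau\in\HH_g$ put $Y:=\Im\tau$, and for
$a\in\C^g$ put $\|a\|^2:=\overline a^{\top}Y^{-1}a$. For
$u\in\frac12\Z^g/\Z^g$ set
\[
\theta_u(z;\tau):=\sum_{\xi\in\Z^g+u}e^{2\pi\ii\,\xi^\top\tau\xi+4\pi\ii\,\xi^\top z},
\qquad w(\tau):=\sum_u|\theta_u(0;\tau)|^2 .
\]
Fix a marking of $X$, with normalized differentials $\omega_1,\dots,\omega_g$
and period matrix $\tau$. Subtracting the formulas for $\sigma_X$ and $\eta_X$
in \cite[\S 6]{BGV} gives
\begin{equation}\label{eq:diff}
\sigma_X-\eta_X=\sum_{i,j}\left(\frac1{2w}\sum_u\overline{\theta_u(0)}\,
\frac{\partial^2\theta_u}{\partial z_i\partial z_j}(0)+\pi (Y^{-1})_{ij}\right)
p_1^*\omega_i\wedge p_2^*\omega_j ,
\end{equation}
where $p_1,p_2$ are the projections of $S$. The two projective structures are
given by the restrictions of $\sigma_X$ and $\eta_X$ to $3\Delta$. So they agree
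if and only if the holomorphic form \eqref{eq:diff} vanishes along $\Delta$.
Nothing else about the two constructions will be used.

Define
\[
F(\tau):=(\det Y)^{1/2}\,w(\tau),\qquad f:=\log F .
\]

\begin{lemma}\label{lem:gauss}
We have
\begin{gather}
w(\tau)=\sum_{m,n\in\Z^g}e^{2\pi\ii\,m^\top(\Re\tau)n-\pi(m^\top Ym+n^\top Yn)},
\label{eq:w}\\
F(\tau)=\sum_{\ell\in\Z^g+\tau\Z^g}e^{-\pi\|\ell\|^2}.\label{eq:F}
\end{gather}
Hence $f$ is positive, and it is invariant under $\operatorname{Sp}(2g,\Z)$ and
under $\tau\mapsto-\overline\tau$. It is additive on block diagonal matrices.
Moreover $F\geq 1/\|\ell\|$ for every nonzero $\ell\in\Z^g+\tau\Z^g$.
\end{lemma}

\begin{proof}
Expand $w$ as a sum over pairs $\xi,\zeta\in\frac12\Z^g$ with
$\xi-\zeta\in\Z^g$. The substitution $m=\xi-\zeta$, $n=\xi+\zeta$ gives
\eqref{eq:w}. Poisson summation in $m$ gives \eqref{eq:F}. So $F$ depends only on
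the isometry class of the period lattice, and it is multiplicative for
orthogonal sums. Finally
$\sum_{k\in\Z}e^{-\pi k^2r^2}=r^{-1}\sum_{k\in\Z}e^{-\pi k^2/r^2}\geq r^{-1}$
for $r>0$.
\end{proof}

We also write $f$ for the induced functions on $A_g$, on $M_g$ and on the
Teichm\"uller space $\mathcal T_g$. Critical points on $M_g$ are understood in
the orbifold sense. Write $\partial f=\sum_{i,j}f_{ij}\,d\tau_{ij}$ with
$f_{ij}=f_{ji}$. The next statement extends a computation made in \cite{BGV} for
$g=1$; compare also the computation of $\overline\partial\beta^\theta$ in
\cite{BV}.

\begin{proposition}\label{prop:grad}
We have
$\sigma_X-\eta_X=4\pi\ii\sum_{i,j}f_{ij}\,p_1^*\omega_i\wedge p_2^*\omega_j$.
The following are equivalent:
\begin{enumerate}
\item $[X]\in Z_g$;
\item $\sum_{i,j}f_{ij}\,\omega_i\omega_j=0$ in $H^0(X,2K_X)$;
\item $[X]$ is a critical point of $f$ on $M_g$.
\end{enumerate}
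\end{proposition}

\begin{proof}
Termwise differentiation and the formula for the derivative of a determinant
give
\[
d_\tau\theta_u=\frac1{8\pi\ii}\sum_{i,j}
\frac{\partial^2\theta_u}{\partial z_i\partial z_j}\,d\tau_{ij},\qquad
\partial\log\det Y=\frac1{2\ii}\sum_{i,j}(Y^{-1})_{ij}\,d\tau_{ij}.
\]
Hence the coefficient in \eqref{eq:diff} is $4\pi\ii f_{ij}$. Restricting to
$\Delta$ shows that (1) and (2) are equivalent. The codifferential of the period
map sends $d\tau_{ij}$ to a fixed nonzero multiple of $\omega_i\omega_j$, so (2)
and (3) are equivalent.
\end{proof}

The following computation will be needed near the boundary of $M_g$.

\begin{lemma}\label{lem:hess}
Let $\tau_0=\operatorname{diag}(\tau_1,\tau_2)$, and let $a,b\in\C^g$ be
supported in the first and the second block respectively. Assume that
$\partial f(aa^\top)=\partial f(bb^\top)=0$ at $\tau_0$. Then for small $s\in\C$,
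\[
f\big(\tau_0+s(ab^\top+ba^\top)\big)=f(\tau_0)-\tfrac14|s|^2\|a\|^2\|b\|^2+O(|s|^3).
\]
\end{lemma}

\begin{proof}
Put $\alpha:=a^\top Y^{-1}a$ and $\beta:=b^\top Y^{-1}b$, with $Y=\Im\tau_0$. Let
$\partial_a$ and $\partial_b$ be the holomorphic derivatives in the directions
$aa^\top$ and $bb^\top$. We have
$\xi^\top(ab^\top+ba^\top)\xi=2(\xi^\top a)(\xi^\top b)$. So, for
$u=(u_1,u_2)$, the theta constant $\theta_u$ at the perturbed matrix is
\[
\theta_{u_1}\theta_{u_2}+2s^2\,\partial_a\theta_{u_1}\,\partial_b\theta_{u_2}+O(s^4);
\]
the odd terms cancel on changing the sign of the first block of $\xi$. Up to
$O(|s|^3)$, the increment of $\log w$ is therefore
$4\Re(s^2\,\partial_a\log w\cdot\partial_b\log w)$. The hypothesis says that
$\partial_a\log w=-\alpha/(4\ii)$ and $\partial_b\log w=-\beta/(4\ii)$. So this
increment is $-\frac14\Re(s^2\alpha\beta)$.

Put $L:=\Im(s\,ab^\top)$. To the same order, the increment of
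$\frac12\log\det Y$ is
\[
-\tfrac12\tr(Y^{-1}LY^{-1}L^\top)
=\tfrac14\Re(s^2\alpha\beta)-\tfrac14|s|^2\|a\|^2\|b\|^2 .
\]
Adding the two increments proves the lemma.
\end{proof}

\section{Finiteness of the critical locus}\label{sec:finite}

We start by recalling the results that we need. \emph{Definable} means definable
in the o-minimal structure $\R_{\rm an,exp}$. This structure has analytic cell
decomposition \cite{DM}, so an infinite definable set contains a nonconstant
real analytic arc. By Bakker and Mullane \cite[Corollary 1.3]{BM}, the periods
of an algebraic relative form in a smooth projective family are definable on any
simply connected semialgebraic open subset of the base.

Let $W$ be a smooth irreducible quasi-projective variety with a polarized
abelian scheme over it. Suppose that the first de Rham cohomology bundle has an
algebraic frame. Near a point $x_0\in W$, let $Q(x)\in\operatorname{GL}_n(\C)$ be
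the matrix whose columns express this frame in a flat integral basis. Then
$dQ=Q\mathsf A$, where $\mathsf A$ is a matrix of algebraic $1$-forms. Let
$G\subset\operatorname{GL}_n(\C)$ be the identity component of the Zariski
closure of the monodromy group.

\begin{theorem}[{\cite[Theorem 1.3 and \S 2]{BT}, \cite[Theorem A]{BCFN}}]\label{thm:AS}
\mbox{}
\begin{enumerate}
\item There is an algebraic subvariety
$\mathcal P\subset W\times\operatorname{GL}_n(\C)$ such that
$(x,a)\mapsto(x,aQ(x))$ identifies a neighborhood of $(x_0,1)$ in $W\times G$
with a neighborhood of $(x_0,Q(x_0))$ in $\mathcal P$.
\item Let $\gamma:(\C,0)\lra(W,x_0)$ be a nonconstant holomorphic germ whose
image is Zariski dense in $W$. Then the Zariski closure of the image of
$t\mapsto(\gamma(t),Q(\gamma(t)))$ has dimension greater than $\dim G$.
\end{enumerate}
\end{theorem}

Here $\mathcal P$ is the period torsor of \cite{BT}. Part (2) is the
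Ax--Schanuel theorem applied to the Zariski closure in question: if its
dimension were at most $\dim G$, the image of $\gamma$ would lie in a proper
subvariety of $W$.

For $v\in T_{x_0}W$ let $\kappa(v)\in\operatorname{End}(\C^n)$ be the derivative
of the Hodge filtration, viewed as the map that sends $H^{1,0}$ to $H^{0,1}$ and
annihilates $H^{0,1}$. The following lemma is standard.

\begin{lemma}\label{lem:higgs}
For every $v\in T_{x_0}W$ we have $\kappa(v)\in\operatorname{Lie}(G)$.
\end{lemma}

\begin{proof}
Passing to a finite \'etale cover, we may assume that the monodromy group lies
in $G$. By the semisimplicity theorem \cite[\S4.2]{D1}, the group $G$ is
reductive. So it is the subgroup of $\operatorname{GL}_n(\C)$ fixing all
$G$-invariant tensors \cite[Proposition 3.1]{D2}. By the theorem of the fixed
part \cite[\S4.1]{D1}, the Hodge components of an invariant tensor are flat.
They are therefore annihilated by $\kappa(v)$, acting as a derivation.
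\end{proof}

\begin{proposition}\label{prop:norm}
Let $B$ be a smooth quasi-projective variety carrying a principally polarized
abelian scheme of relative dimension $g$, such that the map $B\lra A_g$ has
finite fibers. Let $\lambda$ be the determinant of the Hodge bundle, with its
Hodge metric. Let $k\geq1$, and let $s_1,\dots,s_r$ be algebraic sections of
$\lambda^{\otimes k}$ without common zeros. Then $\Phi:=\sum_i\|s_i\|^2$ has only
finitely many critical points on $B$.
\end{proposition}

\begin{proof}
Using a finite cover by Zariski open sets, we may assume that $B$ is affine and
that the de Rham bundle has an algebraic frame whose first $g$ elements span the
Hodge bundle. Let $P(b)$ be the matrix of this frame in a flat integral basis,
and let $\Pi(b)$ consist of its first $g$ columns. Let $J$ be the matrix of the
polarization, with the sign for which $\ii\,\Pi^\top J\overline\Pi$ is positive.
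Denote by $\overline B$ the complex conjugate variety, which has the same points
as $B$. Up to a constant factor,
\[
\Phi(b)=R(b,b)\,\det\big(\ii\,\Pi(b)^\top J\,\overline{\Pi(b)}\big)^k,
\qquad R(b,b'):=\sum_i r_i(b)\overline{r_i(b')},
\]
where the regular functions $r_i$ represent the $s_i$. Note that $R$ is regular
on $B\times\overline B$. Since $B$ is a finite union of simply connected
semialgebraic open sets, $\Phi$ is definable. Suppose that its critical locus is
infinite. Then it contains a nonconstant real analytic arc $c$, defined on an
interval.

\smallskip
\emph{Step 1: the Zariski closure of the arc.}
Let $W_0$ be the Zariski closure in $B\times\overline B$ of the arc
$\gamma(t):=(c(t),c(t))$. As $\gamma$ is analytic, $W_0$ is irreducible and every
subarc is Zariski dense in it. The antiregular involution
$\iota(b,b'):=(b',b)$ fixes the arc pointwise, so it preserves $W_0$.

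Over $B\times\overline B$ consider the product of the given abelian scheme and
its conjugate. It has an algebraic de Rham frame with matrix
$Q(b,b')=\operatorname{diag}(P(b),\overline{P(b')})$. Its moduli map has finite
fibers. Hence $\kappa$ is injective on the tangent spaces of a nonempty smooth
Zariski open subset $W\subset W_0$. After translating the parameter we may assume
that $x_0:=\gamma(0)=(b_0,b_0)$ lies in $W$. The arc extends to a holomorphic
germ $\gamma:(\C,0)\lra(W,x_0)$ with Zariski dense image. Let $G$ and
$\mathcal P$ be as above for this $W$. Then
$G\subset\operatorname{Sp}(J)\times\operatorname{Sp}(J)$.

Let $L\subset\C^{2g}$ be the span of the columns of $\Pi(b_0)$, and put
$T:=T_{x_0}W$. For $v\in T$ write $\kappa(v)=(v_1,v_2)$. Here $v_1$ maps $L$ to
$\overline L$ and annihilates $\overline L$, while $v_2$ maps $\overline L$ to $L$
and annihilates $L$. The antilinear involution $d\iota$ preserves $T$, so
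$T=T_\R\otimes\C$, where $T_\R$ is its fixed space. For $v\in T_\R$ we have
$v_2=\overline{v_1}$. In a unitary basis of $L$ and the conjugate basis of
$\overline L$, the map $v_1$ is given by a symmetric matrix. Therefore
\begin{equation}\label{eq:pos}
\tr(v_1v_2)=\tr(v_1\overline{v_1})>0\qquad\text{for all } v\in T_\R\setminus\{0\}.
\end{equation}

\smallskip
\emph{Step 2: the critical equations are algebraic on $\mathcal P$.}
For $x=(b,b')\in W$ near $x_0$ and $a=(a_1,a_2)\in G$, set
\[
\Psi(x,a):=R(x)\,\det\big(\ii\,(a_1\Pi(b))^\top J\,a_2\overline{\Pi(b')}\big)^k .
\]
This is the value at $(x,aQ(x))$ of a regular function on
$W\times\operatorname{GL}_{4g}(\C)$. Since $d(aQ)=(aQ)\mathsf A$ for constant $a$,
the partial differential $d_x\Psi(x,a)\in T^*_xW$ also depends algebraically on
$(x,aQ(x))$. So there is an algebraic subset $\mathcal Z\subset\mathcal P$ which,
in the coordinates of Theorem \ref{thm:AS}(1), is given by $d_x\Psi=0$.

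For $a=1$, the formula for $\Psi$ defines a holomorphic function near $x_0$ in
$B\times\overline B$, equal to $\Phi$ on the diagonal. Its differential vanishes
at $(b,b)$ whenever $d\Phi(b)=0$. Hence
\begin{equation}\label{eq:inZ}
\big(\gamma(t),Q(\gamma(t))\big)\in\mathcal Z
\end{equation}
for small real $t$, and so for small complex $t$.

\smallskip
\emph{Step 3: the equations are independent.}
Let $\xi=(\xi_1,\xi_2)\in\operatorname{Lie}(G)$. Using $\xi_1^\top J=-J\xi_1$ we get
\[
\frac{d}{ds}\Big|_{s=0}\log\Psi(x,e^{s\xi})=k\tr\big(\mathsf p(x)(\xi_2-\xi_1)\big),
\]
where
\[
\mathsf p(x):=\overline{\Pi(b')}\,\big(\Pi(b)^\top J\,\overline{\Pi(b')}\big)^{-1}\Pi(b)^\top J .
\]
The matrix $\mathsf p(x)$ is the projector whose image is spanned by the columns
of $\overline{\Pi(b')}$ and whose kernel is spanned by the columns of $\Pi(b)$.
To first order in the direction $v\in T$, both subspaces are moved by the
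endomorphism $v_1+v_2$. So the derivative of $\mathsf p$ in this direction is
$[v_1+v_2,\mathsf p(x_0)]=v_2-v_1$. Thus the mixed second derivative of
$\log\Psi$ at $(x_0,1)$ is
\[
\mathsf H(v,\xi)=k\tr\big((v_2-v_1)(\xi_2-\xi_1)\big).
\]
By Lemma \ref{lem:higgs} we may take $\xi=\kappa(v')$ with $v'\in T$. The
symmetric complex bilinear form $\mathsf H(v,\kappa(v'))$ on $T$ satisfies
$\mathsf H(v,\kappa(v))=-2k\tr(v_1v_2)$. By \eqref{eq:pos} it is real and
negative definite on $T_\R$, so it is nondegenerate on $T$. Consequently the map
\[
G\lra T^*,\qquad a\longmapsto d_x\log\Psi(x_0,a),
\]
is a submersion at $a=1$. It follows that $\mathcal Z$ has dimension $\dim G$ at
the point $(x_0,Q(x_0))$.

The Zariski closure of the germ in \eqref{eq:inZ} is irreducible, passes through
this point, and lies in $\mathcal Z$. So its dimension is at most $\dim G$. This
contradicts Theorem \ref{thm:AS}(2).
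\end{proof}

From now on $M$ denotes the moduli space of curves of genus $g$ with a
symplectic level $8$ structure. It is a smooth quasi-projective variety and a
finite orbifold cover of $M_g$.

\begin{theorem}\label{thm:finite}
For every $g\geq1$ the set $Z_g$ is finite. Its subset
$\{[X]\mid\sigma_X=\eta_X\}$ is nonempty.
\end{theorem}

\begin{proof}
We have
\[
F^2=\det Y\cdot\sum_{u,u'}|\theta_u(0;\tau)\,\theta_{u'}(0;\tau)|^2 .
\]
Each product $\theta_u\theta_{u'}$ is a linear combination of squares of first
order theta constants, and these are modular forms of weight one and level $8$
\cite{Ig}. So the products define algebraic sections of $\lambda$ on $M$. They
have no common zero, since $F>0$. The squared Hodge norm of a form $s$ of weight
one is a constant multiple of $\det Y\cdot|s|^2$. By Torelli's theorem the map
$M\lra A_g$ has finite fibers. Hence Proposition \ref{prop:norm} applies to $F^2$
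on $M$, and $Z_g$ is finite by Proposition \ref{prop:grad}.

Let $X$ be the curve $y^2=x^{2g+1}-1$, and let $\zeta$ be a primitive root of
unity of order $2g+1$. The automorphism $x\mapsto\zeta x$ acts on
$x^{i-1}dx/y$ by $\zeta^i$, for $1\leq i\leq g$. So it fixes no nonzero element
of $\operatorname{Sym}^2H^0(X,K_X)$. As $\sigma_X-\eta_X$ is an invariant element
of this space, it vanishes.
\end{proof}

\begin{remark}
The proof shows that $f$ is definable on $M$. Applied to the moduli space of
abelian varieties of level $8$, it also shows that $f$ has finitely many critical
points on $A_g$.
\end{remark}

\section{The boundary of the moduli space}\label{sec:boundary}

In this section and the next, $g\geq2$. We first recall Yamada's sewing formula
\cite{Ya}; see \cite[\S3]{MT} for the complete expansion. Let $X_1,X_2$ be marked
surfaces of positive genus, with period matrices $\tau_1,\tau_2$ and local
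coordinates $z_1,z_2$. Let $a$ and $b$ be the vectors of values of their
normalized differentials at $z_1=0$ and $z_2=0$, in these coordinates. The
surface obtained by sewing with the relation $z_1z_2=t$ has period matrix
\begin{equation}\label{eq:sew}
\begin{pmatrix}
\tau_1+c_1t^2aa^\top+O(t^3)& -2\pi\ii\,t\,ab^\top+O(t^2)\\[2pt]
-2\pi\ii\,t\,ba^\top+O(t^2)&\tau_2+c_2t^2bb^\top+O(t^3)
\end{pmatrix}
\end{equation}
for some scalars $c_1,c_2$.

Fix a singular stable curve $C$ of genus $g$ and of compact type. Its dual graph
is a tree, whose vertices $v$ correspond to the components $C_v$ and whose edges
$e$ correspond to the nodes. Let $x$ be coordinates on the product of the
Kuranishi spaces of the pointed components. On both branches of each node choose
local coordinates depending holomorphically on $x$, with disjoint closed unit
discs. On the rational components we take them to be M\"obius functions. Sewing
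with a parameter $t_e$ at each node gives a Kuranishi family of $C$, with
coordinates $(x,t)$ near the origin \cite[Chapter XI]{ACG}.

Mark each component of positive genus. The period matrix $\tau(x,t)$ is then
holomorphic near the origin, and it has blocks $\tau_{vv'}$ indexed by the
vertices of positive genus. Write $\tau=D+N$, where $D$ consists of the diagonal
blocks, and put $\tau_0:=\tau(0,0)$.

A \emph{link} is an unoriented path $P$ in the tree that joins two distinct
vertices of positive genus and whose interior vertices are rational. Links exist
because all the leaves of the tree have positive genus. Let $l_P$ be the length
of $P$, and put $t_P:=\prod_{e\in P}t_e$. For each end $v$ of $P$, evaluate the
normalized differentials of $C_v$ at the node belonging to $P$, and place the
resulting vector in the block $v$ of $\C^g$. This gives two vectors $a_P,b_P$.
They are nonzero, since a canonical system has no base points. In the ring of
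convergent power series in $(x,t)$, let $\mathfrak m$ be the maximal ideal and let
$\mathcal I$ be the ideal generated by the $t_P$.

\begin{lemma}\label{lem:exp}
We have
\[
N\equiv\sum_Pt_PN_P \pmod{\mathfrak m\mathcal I},\qquad
D\equiv\tau(x,0)+\sum_Pt_P^2D_P\pmod{\mathfrak m\mathcal I^2},
\]
where $N_P$ is a nonzero constant multiple of $a_Pb_P^\top+b_Pa_P^\top$, and
$D_P$ is a constant linear combination of $a_Pa_P^\top$ and $b_Pb_P^\top$.
\end{lemma}

\begin{proof}
Consider a nonconstant monomial $\prod_e t_e^{n_e}$ occurring in $\tau_{vv'}$,
with a coefficient depending on $x$. Let $\Sigma$ be the set of edges with
$n_e>0$. Setting $t_e=0$ for $e\notin\Sigma$ does not change the coefficient. The
period matrix then splits according to the connected components of the forest
with edge set $\Sigma$. Hence $\Sigma$ is a subtree containing $v$ and $v'$.

Sewing a sphere onto a surface by means of a M\"obius coordinate gives back the
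same surface. So if $\Sigma$ had a rational leaf, the restricted period matrix
would not depend on the corresponding $t_e$. Thus all the leaves of $\Sigma$ have
positive genus, and $\Sigma$ contains a link $P$ with one end at $v$.

If $v\neq v'$, the monomial therefore lies in $\mathfrak m\mathcal I$, unless it
equals $t_P$ and $P$ joins $v$ to $v'$. Suppose that $v=v'$. Formula
\eqref{eq:sew}, applied at the node $e$, shows that
$\partial\tau_{vv}/\partial t_e$ vanishes on $\{t_e=0\}$. Hence $n_e\geq2$ for
all $e\in\Sigma$, and the monomial lies in $\mathfrak m\mathcal I^2$ unless it
equals $t_P^2$. This gives the two congruences, with some constant matrices $N_P$
and $D_P$.

To find these matrices, let $e_1,\dots,e_l$ be the edges of $P$, from $v$ to
$v'$. Set $x=0$, and $t_e=0$ for $e\notin P$. Let $z_j$ and $z'_j$ be the
coordinates at the node $e_j$ on the side of $v$ and of $v'$ respectively. Sewing
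along $e_2,\dots,e_l$ attaches a chain of spheres to $C_{v'}$, and the result is
$C_{v'}$ again. The identification is given by
\[
z'_{j+1}=t_{e_{j+1}}\,m_j(z'_j),\qquad 1\leq j<l,
\]
where $m_j$ expresses $1/z_{j+1}$ in terms of $z'_j$. Each $m_j$ is a M\"obius
function, holomorphic at $0$. So the point $z'_1=0$ tends to $z'_l=0$ as $t\to0$,
and at this point $dz'_l/dz'_1$ is $t_{e_2}\cdots t_{e_l}$ times a unit. Now apply
\eqref{eq:sew} at $e_1$, with $a=a_P$ and
\[
b=t_{e_2}\cdots t_{e_l}\,(\mu\, b_P+O(t)),\qquad \mu\neq0 .
\]
The coefficient of $t_P$ in $\tau_{vv'}$ is $-2\pi\ii\,\mu\,a_Pb_P^\top$. The
coefficient of $t_{e_1}^2$ in $\tau_{vv}$ is a multiple of $a_Pa_P^\top$ for all
values of the other parameters, and hence so is the coefficient of $t_P^2$. The
same argument applies at $v'$.
\end{proof}

We will compare $f$ with a proper function. The variety $\overline M_g$ is
projective, and its boundary is the support of an effective Cartier divisor.
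Write the associated line bundle as a quotient of two very ample ones, and give
it the quotient of their Fubini--Study metrics. All of this can be done over
$\R$. Let $\psi$ be minus the logarithm of the norm of the section defining the
divisor. Then $\psi$ is proper and bounded below on $M_g$, is invariant under
complex conjugation, and is smooth and definable on $M$. In the coordinates
above,
\[
\psi=-\sum_ek_e\log|t_e|+\psi_0,\qquad k_e>0,
\]
with $\psi_0$ smooth near the origin.

\begin{proposition}\label{prop:field}
There is a real vector field $V$ such that $Vf<0$ and $V\psi<0$ at all points
$(x,t)$ sufficiently near the origin with all $t_e\neq0$.
\end{proposition}

\begin{proof}
Let $E$ be the real vector field generating the flow $(x,t)\mapsto(x,e^rt)$. At
the origin, $Ef$ tends to $0$ and $E\psi$ tends to $-\sum_e k_e$.

Suppose first that $x=0$ is not a critical point of $f(x,0)$. Choose a constant
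vector field $U$ in the variables $x$ with $Uf(0)<0$, so small that
$|U\psi_0(0)|<\sum_e k_e$. Then $V=E+U$ works.

Suppose now that $x=0$ is critical. We will show that $V=E$ works. By additivity,
$f(x,0)$ is the sum of the values of $f$ on the components of positive genus.
Hence each such $C_v$ is a critical point of $f$ on its own moduli space.
Evaluating the identity in Proposition \ref{prop:grad}(2) at the nodes gives
\begin{equation}\label{eq:crit}
\partial f(a_Pa_P^\top)=\partial f(b_Pb_P^\top)=0\quad\text{at }\tau_0
\end{equation}
for every link $P$. Put $\varepsilon:=\max_P|t_P|$. On holomorphic functions $E$
acts as $\sum_e t_e\partial/\partial t_e$, so it preserves monomial ideals. As
$(x,t)\to0$, Lemma \ref{lem:exp} gives
\begin{gather*}
N=\sum_Pt_PN_P+o(\varepsilon),\qquad EN=\sum_Pl_Pt_PN_P+o(\varepsilon),\\
ED=\sum_P2l_Pt_P^2D_P+o(\varepsilon^2).
\end{gather*}
We have $Ef=df_\tau(ED)+df_\tau(EN)$. By \eqref{eq:crit}, the first term is
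$o(\varepsilon^2)$.

For the second term, note that $f$ is invariant under
$\tau\mapsto\delta\tau\delta$, where $\delta$ is $-1$ on one block and $1$ on the
others. So $df_D$ vanishes on the off-diagonal blocks. For the same reason,
off-diagonal blocks belonging to different pairs of vertices are orthogonal for
the Hessian of $f$ at $\tau_0$. Different links have different pairs of ends.
Therefore
\[
df_\tau(EN)=\Hess_{\tau_0}f\,(N,EN)+o(\varepsilon^2)
=\sum_Pl_P\Hess_{\tau_0}f\,(t_PN_P,t_PN_P)+o(\varepsilon^2).
\]
By \eqref{eq:crit} and Lemma \ref{lem:hess}, the summand indexed by $P$ is a
negative constant times $|t_P|^2$. So $Ef\leq-c\,\varepsilon^2$ near the origin,
for some $c>0$.
\end{proof}

\begin{proposition}\label{prop:compact}
The set
\[
\mathcal K:=\{p\in M\,\mid\,(1-s)\,df_p+s\,d\psi_p=0\ \text{ for some }s\in[0,1]\}
\]
is compact.
\end{proposition}

\begin{proof}
The set $\mathcal K$ is closed and definable. If it is not compact, then
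$\psi(\mathcal K)$ is a definable subset of $\R$ that is not bounded above, so it
contains a half-line. By definable choice and cell decomposition \cite{vdD},
there is a $C^1$ curve $c:(r_0,\infty)\lra\mathcal K$ with $\psi(c(r))=r$. Along
it $s\neq1$ and $(f\circ c)'=-s/(1-s)\leq0$. Hence $f(c(r))$ stays bounded as
$r\to\infty$.

Let $[C]\in\overline M_g$ be an accumulation point of $c(r)$ as $r\to\infty$. The
curve $C$ is singular. If it had a nonseparating node, the vanishing cycle would
be a nonzero vector of the period lattice whose norm tends to $0$ at $[C]$. Then
$f$ would tend to infinity, by Lemma \ref{lem:gauss}. So $C$ is of compact type.
But by Proposition \ref{prop:field}, no convex combination of $df$ and $d\psi$
vanishes at a smooth curve near $C$. This is a contradiction.
\end{proof}

\section{Counting the coincidences}\label{sec:count}

By Theorem \ref{thm:finite}, the critical points of $f$ on $\mathcal T_g$ are
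isolated. For $[X]\in Z_g$ let $\ind(X)\in\Z$ be the index of the gradient of
$f$ at a point of $\mathcal T_g$ over $[X]$. Equivalently, it is the local degree
of the complex conjugate of $\beta^\theta-\beta^\eta$, in holomorphic
coordinates. It is $\pm1$ at a nondegenerate critical point.

\begin{theorem}\label{thm:mass}
For every $g\geq2$,
\[
\sum_{[X]\in Z_g}\frac{\ind(X)}{\#\Aut(X)}\,=\,\frac{B_{2g}}{4g(g-1)} .
\]
\end{theorem}

\begin{proof}
Choose a Riemannian metric on $M$, and a number $r$ such that $\psi<r$ on
$\mathcal K$. The critical points of $f$ and of $\psi$ lie in $\mathcal K$. As
$\psi$ is proper and bounded below, $M_r:=\{\psi\leq r\}$ is a compact manifold
with boundary and a deformation retract of $M$. Along its boundary, the vector
fields $(1-s)\nabla f+s\nabla\psi$ have no zeros, and $\nabla\psi$ points outward.
By the Poincar\'e--Hopf theorem, the indices of $\nabla f$ on $M$ add up to
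$\chi(M)$.

Let $d$ be the degree of the orbifold cover $M\lra M_g$. There are $d/\#\Aut(X)$
points of $M$ over $[X]$. Moreover $\chi(M)/d$ is the orbifold Euler
characteristic of $M_g$, which equals $B_{2g}/(4g(g-1))$ by Harer and Zagier
\cite{HZ}.
\end{proof}

In the next statement the mapping classes may reverse the orientation.

\begin{theorem}\label{thm:real}
Let $g\geq 2$. Every finite subgroup $H$ of the extended mapping class group
fixes a point of $\mathcal T_g$ lying over $Z_g$.
\end{theorem}

\begin{proof}
The fixed locus $\mathcal T_g^H$ is a submanifold, and it is nonempty by
Kerckhoff's theorem \cite{Ke}. The extended mapping class group acts properly
discontinuously, so the translates of $\mathcal T_g^H$ form a locally finite
family. Hence the image of $\mathcal T_g^H$ in $M_g$ is closed.

For $\epsilon>0$ the function $f+\epsilon\psi$ is proper and bounded below on
$M_g$. So its restriction to $\mathcal T_g^H$ has a minimum at some point
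$p_\epsilon$. Both $f$ and $\psi$ are $H$-invariant. The gradient of
$f+\epsilon\psi$ at $p_\epsilon$, for an $H$-invariant metric, is therefore
tangent to $\mathcal T_g^H$, and so it vanishes. Thus the image of $p_\epsilon$ in
$M_g$ lies in the image of $\mathcal K$, which is compact by Proposition
\ref{prop:compact}. Any accumulation point of these images as $\epsilon\to0$ is a
critical point of $f$, and it lies in the image of $\mathcal T_g^H$.
\end{proof}

\begin{corollary}\label{cor:many}
For all sufficiently large $g$ we have $\#Z_g\geq2^{\sqrt g/5}$.
\end{corollary}

\begin{proof}
Choose an odd prime $p$ with $\sqrt g/4\leq p\leq\sqrt g/2$. Choose $r$ with
$2p\leq r<3p$ and $(r-2)(p-1)/2\equiv g\pmod p$. Then
\[
g=ph+(r-2)(p-1)/2
\]
for an integer $h\geq0$. Every subset of $\{3,\dots,p-1\}$ can be completed, by
adding ones and twos, to a list of $r$ nonzero residues modulo $p$ with sum zero.
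Such a list is the list of local monodromies of a cyclic cover of degree $p$ of a
surface of genus $h$. The cover has genus $g$, by the Riemann--Hurwitz formula.

The unordered list depends only on the conjugacy class of the generator of the
deck group in the mapping class group \cite{Ni}. So we obtain $2^{p-3}$ distinct
conjugacy classes of elements of order $p$. By Theorem \ref{thm:real}, each is
represented by an automorphism of a surface in $Z_g$. A surface of genus $g$ has
at most $84(g-1)$ automorphisms. Hence $\#Z_g\geq2^{p-3}/(84(g-1))$, which gives
the claim.
\end{proof}

\section{Comparison with the rigid surfaces}\label{sec:rigid}

We begin with genus one, where the rigid surfaces are the square and the
hexagonal curve.

\begin{proposition}\label{prop:g1}
For an elliptic curve $X$, each of the equalities $\sigma_X=\eta_X$ and
$\beta^\theta_X=\beta^\eta_X$ holds if and only if $j(X)\in\{0,1728\}$.
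\end{proposition}

\begin{proof}
By Proposition \ref{prop:grad}, both equalities say that $\tau=x+\ii\,y$ is a
critical point of $F=\sqrt y\,w$, that is, $w_x=0$ and $h:=w+2yw_y=0$. We may
assume that $\tau$ lies in the standard fundamental domain. Then
$y\geq\sqrt3/2$ and $q:=e^{-\pi y}<1/15$. By \eqref{eq:w},
\[
w_x=-8\pi\sum_{m,n\geq1}mn\sin(2\pi mnx)\,q^{m^2+n^2}.
\]
Since $|\sin kt|\leq k|\sin t|$, the terms with $(m,n)\neq(1,1)$ contribute to
the sum at most
\[
q^2|\sin2\pi x|\Big(\big(\textstyle\sum_{m\geq1}m^2q^{m^2-1}\big)^2-1\Big)
\leq\frac{q^2|\sin 2\pi x|}{100}
\]
in absolute value. So $w_x=0$ forces $2x\in\Z$.

Next, writing $k=m^2+n^2$,
\[
h_y=\pi\sum_{m,n\in\Z}\cos(2\pi mnx)\,k\,(2\pi yk-3)\,q^k .
\]
As $2\pi y>5$, we have $0<2\pi yk-3\leq\frac52k(2\pi y-3)$ for $k\geq1$. The terms
with $mn=0$ are nonnegative, and they contribute at least $4\pi(2\pi y-3)q$. In
absolute value, the other terms contribute at most this amount multiplied by
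\[
\frac52\sum_{m,n\geq1}k^2q^{k-1}\,\leq\,10q+\frac52\sum_{k\geq5}k^3q^{k-1}\,<\,0.7 .
\]
Hence $h_y>0$. So each of the lines $x=0$ and $x=\frac12$ contains at most one
critical point with $y\geq\sqrt3/2$. The points $\ii$ and $e^{\pi\ii/3}$ are
critical, since they correspond to rigid curves.
\end{proof}

For $g\geq2$ the rigid surfaces are also called quasiplatonic. Their number in
genus $g$ is at most $g^{O(\log g)}$ \cite{SW}. So by Corollary \ref{cor:many}
their proportion in $Z_g$ tends to zero. The next result covers the small genera
as well.

\begin{theorem}\label{thm:nonrigid}
The set $Z_g$ coincides with the set of rigid surfaces of genus $g$ if and only
if $g=1$.
\end{theorem}

\begin{proof}
In view of Proposition \ref{prop:g1}, let $g\geq2$. Put $(e,n):=(0,g+1)$ if
$g\neq3$, and $(e,n):=(1,3)$ if $g=3$. Consider the curves of genus $g$
\[
X_t:\quad y^2=x^e(x^{2n}-tx^n+1),\qquad t\in\C\setminus\{\pm2\}.
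\]
The dihedral group generated by $x\mapsto e^{2\pi\ii/n}x$ and $x\mapsto1/x$
preserves the branch set. Its lifts form a group $\Lambda\subset\Aut(X_t)$ of
order $4n$. The quotient map is $x^n+x^{-n}$, and it is branched over the four
points $2,-2,t,\infty$. So $H^0(X_t,2K_{X_t})^\Lambda$ has dimension one.

Fix a real $t>2$, and let $H$ be generated by $\Lambda$ and
$(x,y)\mapsto(\overline x,\overline y)$. The fixed locus $\mathcal T_g^\Lambda$ is
the Teichm\"uller space of the sphere with four marked points. It is a disc,
namely the universal cover of the parameter space $\C\setminus\{\pm2\}$. The
conjugation acts on it as an antiholomorphic involution covering
$t\mapsto\overline t$. The fixed locus $\mathcal T_g^H$ of this involution is
connected and lies over the real axis, so it lies over $(2,\infty)$. By Theorem
\ref{thm:real}, we have $[X_t]\in Z_g$ for some real $t>2$.

It remains to show that $\Aut(X_t)=\Lambda$ for every real $t>2$, for then $X_t$
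is not rigid. The branch points are the solutions of $x^n=\rho^{\pm1}$, for some
real $\rho>1$, together with $0$ and $\infty$ if $e=1$. Let $\Gamma$ be the finite
group of M\"obius transformations preserving them. It contains our dihedral group
of order $2n\geq6$, so it is dihedral, octahedral or icosahedral. If it is
dihedral, its cyclic subgroup of index two consists of rotations
$x\mapsto\zeta x$ preserving $\{x^n=\rho\}$. Then $\Gamma$ has order $2n$, as
required.

In the other cases $n\leq5$, so there are at most $10$ branch points. An
icosahedral group has no orbit of this size. So $\Gamma$ is octahedral and $n=3$,
since $n=4$ does not occur. After rescaling $x$, the branch points are then the
vertices of a regular octahedron or of a cube, and they are permuted by
$x\mapsto-1/\overline x$. The two finite nonzero values of $x^3$ at the branch
points would thus have a negative ratio. But their ratio is $\rho^{\pm2}$. This
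completes the proof.
\end{proof}

\begin{remark}
In genus two, $\sigma_X=\eta_X$ is equivalent to $[X]\in Z_2$, and a nonrigid
point can be given explicitly. Take
\[
\tau=\frac{1+\ii}{2}\,A,\qquad A=\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\]
Then $\|m+\tau n\|^2=m^\top A^{-1}m+(m+An)^\top A^{-1}(m+An)$. So the period
lattice is
\[
\{(p,p')\in\mathsf A_2^*\oplus\mathsf A_2^*\,\mid\,p-p'\in\mathsf A_2\},
\]
where $\mathsf A_2$ is the hexagonal root lattice. It is preserved by the Weyl
groups of the two summands and by their interchange, and these act irreducibly on
$\R^4$. Hence $\sum_\ell e^{-\pi\|\ell\|^2}\ell\otimes\ell$ is a scalar. This
means that the lattice is critical for the sum \eqref{eq:F} among all lattices of
covolume one. In particular $\tau$ is a critical point of $f$.

The abelian surface is isogenous to the square of $\C/\Z[\ii]$. If it were a
polarized product, both factors would be $\C/\Z[\ii]$, by Proposition
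\ref{prop:g1}. This is impossible, because the minimum of $\|\ell\|^2$ for
$\ell\neq0$ is $4/3$. So it is the Jacobian of a curve in $Z_2$. The rigid curves
of genus two are $y^2=x^5-x$, $y^2=x^6-1$ and $y^2=x^5-1$, and none of their
Jacobians is isogenous to this surface. Thus $\#Z_2\geq4$. The automorphism
groups of the rigid curves have orders $48$, $24$ and $10$, and the identity
\[
\frac1{48}-\frac1{24}+\frac1{10}-\frac1{12}=-\frac1{240}
\]
shows that Theorem \ref{thm:mass} is compatible with $\#Z_2=4$. We have not
proved this equality.
\end{remark}

\end{document}
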